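\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\KK}{\mathbb K}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\sB}{\mathsf B}
\newcommand{\sR}{\mathsf R}
\newcommand{\sY}{\mathsf Y}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Genus-one FJRW invariants via hypergeometric determinants}
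\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a closed formula for the genus-one FJRW potential of an arbitrary LG pair $(W,G)$ along a multi-parameter mirror map. It is built from minors of a hypergeometric matrix and from explicit rational functions. For a Fermat polynomial with any exponents and any group, it determines all genus-one invariants with narrow marginal insertions. For every Calabi--Yau polynomial, Fermat or not, it gives a one-parameter formula of BCOV type. In particular, the first primitive invariant of $(x_1^N+\dots+x_N^N,\mu_N)$ is $(-1)^N(\chi-N!)/(24N^N)$, where $\chi$ is the Euler characteristic. The case $N=3$ is the value $1/108$ found by Li, Li, Shen and Zhou.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

A \emph{Landau--Ginzburg (LG) pair} $(W,G)$ consists of a quasi-homogeneous polynomial $W(x_1,\dots,x_N)$ of weights $q\in(0,\frac12]^N$ and a group $G$ of diagonal symmetries of $W$ containing $J=\exp(2\pi\sqrt{-1}\,q)$. As usual, $W$ has an isolated critical point and no term $x_ix_j$ with $i\ne j$. Put
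$$M=\{a\in\Q^N:\exp(2\pi\sqrt{-1}\,a)\in G\},\qquad |a|=a_1+\dots+a_N,\qquad \hat c=N-2|q|.$$
The narrow part of the state space of Fan, Jarvis and Ruan \cite{FJR} has a basis $\phi_\theta$ indexed by $\theta\in M\cap(0,1)^N$, with unit $\phi_q$. We call such a $\theta$ \emph{marginal} if $|\theta|=|q|+1$. For a combination $\tau$ of marginal elements, the genus-one potential is
$$\cF_1(\tau)=\sum_{\ell\ge1}\frac1{\ell!}\langle\tau,\dots,\tau\rangle^{(W,G)}_{1,\ell}.$$
As in \cite{LLSZ}, the invariants are degrees of the cosection localized virtual class of \cite{CLL}. They differ from those of \cite{FJR} by $(-1)^\ell$. If $|q|=1$ and $J^2$ is narrow, they include the \emph{primitive invariants} $\Theta_{1,\ell}=\langle\one_{J^2},\dots,\one_{J^2}\rangle_{1,\ell}$.

Few of these potentials are known when the theory is not semisimple. Guo and Ross \cite{GR} computed $\cF_1$ for the Fermat quintic with the group $\mu_5$. For the Fermat cubic with the group $\mu_3$, Li, Li, Shen and Zhou \cite{LLSZ} proved that $\Theta_{1,3}=1/108$, and Li, Shen and Zhou \cite{LSZ} reconstructed the theory in all genera from this number. More recently, Chang, Chao and Fan \cite{CCF} gave an argument for the all-genus LG/CY correspondence of the quintic, and stated it for weighted Fermat Calabi--Yau quotients. That correspondence compares $\cF_1$ with a Gromov--Witten potential, which for hypersurfaces in projective space was computed by Zinger \cite{Zin}. A genus-one correspondence for the B-model is proved in \cite{TY}. We use no LG/CY correspondence.\\

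\paragraph*{\bf Main result}
Let $A=\{b\in M\cap[0,1)^N:|b|=1\}$, the set of elements of $G$ of age one. Take a variable $t_b$ for each $b\in A$, and write $b(n)=\sum n_bb$ for $n\in\Z_{\ge0}^A$. For $\alpha,\beta\in M\cap(0,1)^N$ put
\begin{equation}\label{Pi}
\Pi_{\beta\alpha}(t)=\sum_{n:\ \alpha+b(n)\in\beta+\Z^N}(-1)^{|\alpha+b(n)-\beta|}\,\frac{t^n}{n!}\prod_{j=1}^N\frac{\Gamma(\alpha_j+b(n)_j)}{\Gamma(\beta_j)}.
\end{equation}
The column $\alpha=q$ is the $I$-function. It defines the mirror map:
$$I_0=\Pi_{qq},\qquad \tau(t)=\sum_{\theta\ \mathrm{marginal}}\frac{\Pi_{\theta q}}{I_0}\,\phi_\theta.$$

The formula uses two families of determinants, indexed by $k\in\Q$.
\begin{itemize}
\item Let $D_k$ and $D_{<k}$ be the principal minors of $\Pi$ on the indices with $|\alpha|\le k$ and $|\alpha|<k$. Put $\delta_k=D_k/D_{<k}$.
\item Let $f=y_1+\dots+y_N+\sum_{b\in A}t_by^b$ and $f_j=y_j\,\partial f/\partial y_j$. On the span of the monomials $y^a$ with $a\in M$, $a\ge0$, $|a|=k$, define $\Phi_k(y^a)=y^{\{a\}}\prod_jf_j^{\lfloor a_j\rfloor}$, where $\{a\}\in[0,1)^N$ is the fractional part. Put
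$$\rho_k=\prod_{i=0}^{N+1}(\det\Phi_{k+1-i})^{(-1)^i\binom{N+1}{i}}.$$
\end{itemize}
Empty determinants are $1$. Both $\delta_k$ and $\rho_k$ equal $1$ at $t=0$, and they are identically $1$ unless $k$ is the age of an element of $G$ (see Lemma \ref{rho}). With $\mu_k=k-N/2$, set
\begin{equation}\label{T}
\cT=\sum_k\Big(\frac{\mu_k}2\log\delta_k+\kappa(\mu_k)\log\rho_k\Big),\qquad \kappa(\mu)=\frac{\mu(\mu+1)}4+\frac{2-\hat c}{48}.
\end{equation}

This definition makes sense for any finite diagonal group and any vector $q$. For disjoint subsets $K,S\subset\{1,\dots,N\}$ with $S\neq\emptyset$, let $G_K\subset G$ be the subgroup fixing $x_j$ for all $j\in K$, and let $G_{K,S}$ be its image in $(\C^*)^S$. Let $\cT_{K,S}$ be the series \eqref{T} for the group $G_{K,S}$ and the vector $(q_j)_{j\in S}$, where we keep the variables $t_b$ with $b\in A$, $\supp b\subset S$, and set any others to zero. Finally, $[\,\cdot\,]_S$ retains the monomials $t^n$ with $\supp b(n)=S$.

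\begin{theorem}\label{main}
For every LG pair $(W,G)$,
$$\cF_1(\tau(t))=\frac{\chi}{24}\log I_0+\sum_{K,S}c_{K,S}\,[\cT_{K,S}]_S,$$
where
$$\chi=\frac1{|G|}\sum_{g,h\in G}\ \prod_{j:\,g_j=h_j=1}\Big(1-\frac1{q_j}\Big),\qquad c_{K,S}=\frac{|G_K|^2}{|G|\,|G_{K,S}|}\prod_{j\in K}\Big(-\frac1{q_j}\Big).$$
If only variables $t_b$ with all $b_j>0$ are kept, the sum over $K,S$ is simply $\cT$.
\end{theorem}

Suppose $W=x_1^{r_1}+\dots+x_N^{r_N}$, with arbitrary exponents and arbitrary $G$. Then each marginal $\theta$ equals $q+b$ for some $b\in A$, and the coefficient of $\phi_\theta$ in $\tau$ is $t_b+O(t^2)$. So the theorem determines \emph{every} genus-one invariant with narrow marginal insertions. If moreover $|q|=1$ and $G\subset\mathrm{SL}_N$, all other narrow primary invariants of genus one vanish, by the dimension constraint and the unit axiom.

For other $W$ there may be a marginal $\theta$ with some $\theta_j<q_j$. The theorem still holds, but it computes $\cF_1$ only on the image of $\tau$. We do not determine $\cF_1$ off that image, and we do not treat broad insertions.

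In the Calabi--Yau case the direction $b=q$ gives a formula of the kind predicted in \cite{BCOV}. No Fermat, invertibility or Gorenstein hypothesis is needed.

\begin{corollary}\label{CY}
Let $|q|=1$, and let $G=\langle J\rangle$ have order $d$. Put $t_q=t$, and $t_b=0$ for $b\ne q$. Then
$$\cF_1(\tau(t))=\frac\chi{24}\log I_0-\frac12\sum_{k=1}^{N-2}\log D_k-\frac{(N-1)(3N-8)}{48}\log\Big(1-(-t)^d\prod_jq_j^{dq_j}\Big).$$
\end{corollary}

\begin{corollary}\label{Fermat}
For $(x_1^N+\dots+x_N^N,\mu_N)$ with $N\ge3$, put
$$I_k=\sum_{m\ge0}(-1)^{Nm}\,\frac{\Gamma(m+\frac{k+1}N)^N}{\Gamma(\frac{k+1}N)^N}\,\frac{t^{Nm+k}}{(Nm+k)!},\qquad\chi=\frac{(1-N)^N+N^2-1}N.$$
Then $D_k$ is the Wronskian of $I_0,\dots,I_{k-1}$, and Corollary \ref{CY} computes $\sum_\ell\Theta_{1,\ell}(I_1/I_0)^\ell/\ell!$. In particular,
$$\Theta_{1,N}=\frac{(-1)^N(\chi-N!)}{24\,N^N}.$$
\end{corollary}

The strategy of removing rational tails and then applying Givental's genus-one formula to a twisted theory is due to Guo and Ross \cite{GR}; see \cite{KLho} for its Gromov--Witten counterpart. The wall-crossing that removes the tails is known for Fermat polynomials with the group $\langle J\rangle$ \cite{Zho,CJR}. We prove the version we need by a variant of Zhou's master space. The main new step is the evaluation of Givental's formula for an arbitrary group. To compute the derivative in $t_b$, we set the vector of equivariant parameters equal to $b$. A shift of these parameters by $b$ is then a rescaling, and this determines the required trace of the $R$-matrix. Vectors $b$ with a zero entry are reached by a toric degeneration.\\

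\paragraph*{\bf Plan of the paper}
Section \ref{sec:light} reduces $\cF_1$ to integrals of Euler classes. Section \ref{sec:phase} evaluates these integrals and proves Theorem \ref{main}. Section \ref{sec:explicit} derives the corollaries and works out the remaining elliptic Fermat pairs.

\section{The genus-one potential via light markings}\label{sec:light}

We use rational cohomology. We write $e_1,\dots,e_N$ for the standard basis of $\Z^N$, and $\{a\}_+$ for the representative of $a$ modulo $\Z^N$ in $(0,1]^N$. In a product over $c<a_j$, the index $c$ runs over $a_j+\Z$.

\subsection{Witten's top Chern class with colliding markings}
Call $b\in M$ \emph{admissible} if $m\cdot b\ge0$ for every monomial $x^m$ of $W$. Since $m\cdot q=1$ and $m\cdot M\subset\Z$, the vector $\theta-q$ is admissible whenever $\theta\in M$ has positive entries. The next proof uses a standard constraint on the monomials of $W$, cf.\ \cite{KS}.

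\begin{lemma}\label{positive}
If $\theta\in M$ has positive entries and $\theta\ne q$, then $|\theta|>|q|$. Consequently $q+b\in(0,1]^N$ for all $b\in A$.
\end{lemma}

\begin{proof}
Put $v=\theta-q$ and list its negative entries as $v_{j_1}\le\dots\le v_{j_p}$. Fix $r\le p$. As $v$ is admissible, $W$ vanishes on the coordinate subspace with coordinates $x_{j_1},\dots,x_{j_r}$. The critical point is isolated, so at least $r$ partial derivatives $\partial_kW$ are not identically zero there. For each such $k$, the polynomial $W$ contains the product of $x_k$ with a monomial of degree at least two in these coordinates. Hence $v_k\ge2|v_{j_r}|$. We can therefore choose distinct $k_1,\dots,k_p$ with $v_{k_r}\ge2|v_{j_r}|$, and $|v|>0$ follows.

If $b\in A$ and $q_j+b_j>1$, the first claim applied to $q+b-e_j$ gives $b=e_j$, which is not in $A$.
\end{proof}

Let $C$ be a nodal curve of genus one with smooth markings $p_1,\dots,p_n$, which may coincide. A \emph{$G$-spin structure of type} $(b_1,\dots,b_n)\in M^n$ consists of a balanced orbifold structure at the nodes, a representable sum of line bundles $L=L_1\oplus\dots\oplus L_N$, and isomorphisms
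\begin{equation}\label{spin}
\bigotimes_jL_j^{m_j}\cong\omega_C^{\,m\cdot q}\Big(-\sum_i(m\cdot b_i)\,p_i\Big),\qquad m\in M^\vee,
\end{equation}
which are multiplicative in $m$. These exist exactly when $\sum b_i\in\Z^N$. On a smooth curve they form a torsor under $H^1(C,G)=G^2$, and each has automorphism group $G$. For a family over $B$ they form a stack $\widetilde B\to B$ that is proper, flat and quasi-finite of degree $|G|$. For $B=\Mbar_{1,n}$ and $b_i=\theta_i-q$, this is the usual moduli space with insertions $\phi_{\theta_i}$, with the orbifold structure at the markings forgotten.

Let the $b_i$ be admissible. Then \eqref{spin} makes $W(s)$ a section of $\omega_C$ for each section $s$ of $L$. We use the following topological form of Witten's top Chern class. Choose a vector bundle $E^1$ on $\widetilde B$ with a map to the fiberwise $L$-valued $(0,1)$-forms supported away from the special points, such that $E^1$ surjects onto each $H^1(C,L)$. The pairs $(s,e)$ with $s$ a smooth section of $L$, $e\in E^1$ and $\bar\partial s=e$ form a vector bundle $E^0$. On its total space, $E^1$ has a section and a cosection,
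$$\eta(s,e)=e,\qquad\sigma_{(s,e)}(e')=\int_C\sum_j\partial_jW(s)\wedge e'_j.$$
By Stokes' theorem $\sigma(\eta)=0$. Let $\sigma^\dagger$ be the section dual to $\sigma$ for a Hermitian metric. Then $\sigma(\eta+\sigma^\dagger)=|\sigma|^2$. At a zero of $\eta+\sigma^\dagger$ the section $s$ is therefore holomorphic, and $dW(s)=0$ by Serre duality, so $s=0$.

\emph{Witten's class} is the Euler class of $E^1$ localized by $\eta+\sigma^\dagger$, integrated along the fibers of $E^0$. It is independent of the choices and commutes with base change, so it is also defined equivariantly. It equals the cosection localized class. Indeed, the graphs of $k\eta$ lie in $\ker\sigma$ and tend to the normal cone as $k\to\infty$, and the localized Gysin map is the intersection with the graph of $-\sigma^\dagger$; see \cite[Appendix]{KL} and \cite[Section 5]{CLL}. We write $\Omega=\Omega_{b_1,\dots,b_n}$ for its push-forward to $B$.

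We also need a \emph{twisted class} $\Omega^\lambda$, where $\lambda=(\lambda_1,\dots,\lambda_N)$ are equivariant parameters. It is the push-forward of $\prod_je_{\lambda_j}(R\pi_*L_j)^{-1}$ from the stack defined by \eqref{spin} with $q$ replaced by $0$. On $\Mbar_{1,n}$, for types in $[0,1)^N$, it is the equivariant Gromov--Witten class of $\cX=[\C^N/G]$.

The following lemma extends Polishchuk's vanishing theorem for $r$-spin curves \cite{Pol}.

\begin{lemma}\label{vanishing}
On $\Mbar_{1,n}$ take types $\theta_i-q$ with $\theta_i\in M\cap(0,1]^N$. If some entry of $\theta_1$ equals $1$, then $\Omega=0$.
\end{lemma}

\begin{proof}
Let $K=\{j:\theta_{1j}=1\}$. Since $\C^K$ is the fixed locus of a symmetry, $W|_{\C^K}\ne0$. Allow $s_j$ a simple pole at $p_1$ for $j\in K$. By \eqref{spin}, $W(s)$ then has at most a simple pole, and only the monomials of $W|_{\C^K}$ contribute to it. On a finite \'etale cover we may thus identify the polar parts with vectors $v\in\C^K$, so that the residue of $W(s)$ is $W(v)$.

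The pairs $(s,e)$ with polar part $v$ form an affine bundle modeled on $E^0$. On it, $\sigma(\eta)=\pm2\pi\sqrt{-1}\,W(v)$. Choose $v$ so that this number is $1$, and consider the polar parts $(\epsilon^{q_j}v_j)_j$ for $0\le\epsilon\le1$. Then $\sigma(\eta+\sigma^\dagger)=\epsilon+|\sigma|^2$. This homotopy has no zeros for $\epsilon>0$, so the localized Euler class vanishes.
\end{proof}

Let $\Mbar_{1,0|n}$ be Hassett's space \cite{Has} of genus-one curves with $n$ markings of infinitesimal weight. Its curves are smooth or are cycles of rational curves. Hence $\omega=\pi^*\EE$, where $\EE$ is the Hodge bundle.

\begin{lemma}\label{concave}
Let $b_i\in A\cup\{0\}$ and $S=\supp\sum b_i$. Over $\Mbar_{1,0|n}$, the set $K_L$ of those $j\notin S$ for which $L_j$ is trivial on the fiber is locally constant. Witten's class equals
$$\prod_{j\in K_L}\Big(1-\frac1{q_j}\Big)\cdot e\Big(\bigoplus_{j\in S}R^1\pi_*L_j\Big).$$
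\end{lemma}

\begin{proof}
For $j\in S$, the bundle $L_j$ has nonpositive degree on every component and negative total degree. So $H^0(L_j)=0$. For $j\notin S$ it is fiberwise torsion. Its triviality is then an open and closed condition, and it has no cohomology when nontrivial. We may thus take $E^1=R^1\pi_*L$, so that $E^0=\bigoplus_{j\in K_L}\pi_*L_j$ and $\eta=0$.

Suppose $x^m=x_kx^{m'}$ is a monomial of $W$ with $\supp m'\subset K_L$. Then $b_{ik}=m\cdot b_i$ is an integer in $[0,1)$ for each $i$. So $k\notin S$, and \eqref{spin} gives $k\in K_L$. It follows that $\partial_kW$ vanishes on $\C^{K_L}$ for $k\notin K_L$, and that $W|_{\C^{K_L}}$ has an isolated critical point. On each fiber, $\sigma^\dagger$ is the conjugate of the gradient of $W|_{\C^{K_L}}$. Its degree is $(-1)^{|K_L|}$ times the Milnor number $\prod_{j\in K_L}(1/q_j-1)$.
\end{proof}

In particular, $n=1$ and $b_1=0$ give $\langle\phi_q\psi\rangle_{1,1}=\chi/24$.

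\subsection{Wall-crossing}

\begin{lemma}\label{tail}
Consider a family $C=C'\cup T$, where $C'$ is generically smooth and $T$ is a smooth rational tail attached at $p\in C'$. Suppose the markings on $T$ have types $b_i\in A$, $i\in I$, and all lie at one point $p_I$. Let $z$ be the class of the tangent line at $p_I$. Then
\begin{align*}
\Omega(C)&=\Omega(C')\prod_j\prod_{0<c<a_j}(-cz),&&a=q+\sum_{i\in I}b_i,\quad p\text{ of type }\{a\}_+-q;\\
\Omega^\lambda(C)&=\Omega^\lambda(C')\prod_j\prod_{0\le c<a_j}(\lambda_j-cz),&&a=\sum_{i\in I}b_i,\quad p\text{ of type }\{a\}.
\end{align*}
\end{lemma}

\begin{proof}
The sections of $L|_{C'}$ vanishing at the node define a $G$-spin structure $L'$ in which $p$ has type $\{a\}_+-q$. For smooth $C'$ this is a bijection on isomorphism classes, so the map $L\mapsto L'$ has degree one.

Canonically $\omega_C|_T=\cO(-p_I)$, so $L_j|_T=\cO(-a_jp_I)$ as a $\Q$-line bundle. Let $x$ be a coordinate on $T$ that vanishes at $p_I$ and is infinite at the node. Then $H^0(T,L_j)=0$, and $H^1(T,L_j)$ has the \v Cech basis $x^c$, $0<c<a_j$. Its Chern roots are $-cz$. Take $E^1=E^1(L')\oplus H^1(T,L)$, with the second summand represented by forms on $T$. Every pair in $E^0$ then vanishes on $T$. Hence $E^0=E^0(L')$, and $\eta$ and $\sigma$ have no component along $H^1(T,L)$. This proves the first formula.

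The second follows in the same way from the sequence $0\to L'\to L\to L|_T\to0$. If $a_j$ is a positive integer, changing the $j$-th entry of the type of $p$ from $1$ to $0$ gives the extra factor $\lambda_j$. If $a_j=0$, then $L_j$ is trivial on $T$ and contributes no factor.
\end{proof}

For a system of classes $\Xi_{b_1,\dots,b_n}$, write
$$\langle\!\langle\Xi\rangle\!\rangle=\sum_{n\ge1}\ \sum_{b_1,\dots,b_n\in A}\frac{t_{b_1}\cdots t_{b_n}}{n!}\int_{\Mbar_{1,0|n}}\Xi_{b_1,\dots,b_n}.$$
Let $\one_\alpha$, $\alpha\in M\cap[0,1)^N$, be the standard basis of the orbifold cohomology of $\cX$. The $I$-function of $\cX$ is
\begin{equation}\label{IX}
\sum_n\frac{t^nz^{1-|n|}}{n!}\prod_j\prod_{0\le c<b(n)_j}(\lambda_j-cz)\,\one_{\{b(n)\}}=z\one_0+\tau'(t)+O(z^{-1}).
\end{equation}
The expansion has this form because the coefficient of $\one_\alpha$ is homogeneous of degree $1-|\alpha|$ in $(\lambda,z)$, and each term with $n\neq0$ and $\{b(n)\}=0$ is divisible by two of the $\lambda_j$.

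\begin{proposition}\label{wall}
We have
$$\langle\!\langle\Omega\rangle\!\rangle=\cF_1(\tau(t))-\frac\chi{24}\log I_0.$$
The series $\langle\!\langle\Omega^\lambda\rangle\!\rangle$ is the genus-one potential of $\cX$ at $\tau'(t)$, and this remains true with $c_1(\EE)$ inserted on both sides.
\end{proposition}

\begin{proof}
For any $\theta\in M\cap(0,1]^N$, let the insertion $\phi_\theta$ mean a marking of type $\theta-q$. For a set $I$ of markings with types in $A$, put
$$\nu_I(z)=\Big[z^{1-|I|}\prod_j\prod_{0<c<a_j}(-cz)\Big]_{\ge0}\phi_{\{a\}_+},\qquad a=q+\sum_{i\in I}b_i,$$
where the bracket discards negative powers of $z$. By Lemma \ref{positive}, $\nu_{\{i\}}=\phi_{q+b_i}$.

Consider Hassett spaces with two kinds of markings. Heavy markings have weight $1$ and may carry $\psi$-classes, which we omit from the notation. The other markings have types in $A$, and we lower their weights from near $1$ to near $0$ along a generic path. When the total weight of a set $I$ passes through $1$, the space changes from $\Mbar_+$ to $\Mbar_-$. Here $\Mbar_+$ is the blow-up of $\Mbar_-$ along the locus $\Delta$ where the markings in $I$ coincide \cite{Has}. The locus $\Delta$ is the Hassett space in which $I$ is replaced by one heavy marking $p$. Its normal bundle is $T_p^{\oplus(|I|-1)}$.

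Let $Z$ be the blow-up of $\Mbar_-\times\mathbb P^1$ along $\Delta\times0$. Pull back the universal curve to $Z$, and blow up the section $p$ over the exceptional divisor. We obtain a family of pointed nodal curves that is equivariant for $\C^*$ acting with weight $\xi$ on $T_0\mathbb P^1$. There are three fixed loci:
\begin{itemize}
\item $\Mbar_-$ with its universal curve, with normal Euler class $-\xi$;
\item $\Mbar_+$ with its universal curve, with normal Euler class $\xi$ minus the exceptional divisor;
\item $\Delta$, with normal Euler class $\xi z^{|I|-1}$, where $z=-\psi_p-\xi$. The family over it is that of Lemma \ref{tail}, with this $z$.
\end{itemize}
Expand the localization formula for $\int_Z\Omega$ at $\xi=\infty$. The coefficient of $\xi^{-1}$ must vanish, which gives
$$\int_{\Mbar_-}\Omega=\int_{\Mbar_+}\Omega+\big(\text{integral over $\Delta$ with $\nu_I(-\psi_p)$ inserted at }p\big).$$
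Now use induction on the number of non-heavy markings. The integral over any of these spaces is a sum over the partitions of those markings into blocks of total weight at most $1$, where each block $I$ is replaced by a heavy insertion $\nu_I(-\psi)$. In the last chamber all partitions occur. Therefore
$$\langle\!\langle\Omega\rangle\!\rangle=\sum_{\ell\ge1}\frac1{\ell!}\langle\nu(-\psi),\dots,\nu(-\psi)\rangle_{1,\ell},$$
where $\nu$ is the exponential generating series of the $\nu_I$.

In $\nu$, the element $\phi_\theta$ occurs with the power $z^{1+|q|-|\theta|}$. By Lemma \ref{vanishing} we may drop the $\theta$ that are not narrow. Lemma \ref{positive} then gives $\nu(z)=(I_0-1)z\phi_q+I_0\tau$. The dilaton equation and $\langle\phi_q\psi\rangle_{1,1}=\chi/24$ yield the first claim. The same argument applies to $\Omega^\lambda$ and to $c_1(\EE)\Omega^\lambda$, with $\nu=\tau'$ by \eqref{IX}.
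\end{proof}

\subsection{Reduction to Euler classes}
For any finite $G\subset(\C^*)^N$ and any $q\in\Q^N$, define
\begin{equation}\label{G}
\cG=\langle\!\langle\Omega^\lambda\rangle\!\rangle+\sum_jq_j\frac{\partial}{\partial\lambda_j}\langle\!\langle c_1(\EE)\,\Omega^\lambda\rangle\!\rangle.
\end{equation}
Say that $t^n$ has \emph{full support} if all entries of $b(n)$ are positive. For such a monomial, $\bigoplus_jR^1\pi_*L_j$ is a vector bundle of rank $|n|$ on a space of dimension $|n|$, and $\pi_*L=0$. As $c_1(\EE)^2=0$, the coefficient of $t^n/n!$ in $\cG$ is
\begin{equation}\label{euler}
\int e\Big(\bigoplus_jR^1\pi_*L_j\otimes\EE^{q_j}\Big).
\end{equation}
In particular, it is independent of $\lambda$. Define $\cG_{K,S}$ in the same way as $\cT_{K,S}$.

\begin{proposition}\label{faces}
We have $\langle\!\langle\Omega\rangle\!\rangle=\sum_{K,S}c_{K,S}\,[\cG_{K,S}]_S$.
\end{proposition}

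\begin{proof}
Fix types $b_i\in A$ with $\supp\sum b_i=S$. After adjoining a root of $\EE$, tensoring $L_j$ by $\EE^{q_j}$ identifies the structures \eqref{spin} for $0$ with those for $q$. In Lemma \ref{concave}, expand
$$\prod_{j\in K_L}(1-1/q_j)=\sum_{K\subset K_L}\prod_{j\in K}(-1/q_j).$$
On a smooth curve there are $|G_K|^2$ structures with $K\subset K_L$, each counted with weight $1/|G|$. Forgetting $L_j$ for $j\notin S$ maps them evenly onto the $|G_{K,S}|^2$ structures for $G_{K,S}$, each counted with weight $1/|G_{K,S}|$. The integral of the Euler class over this locus is thus $|G_K|^2/(|G||G_{K,S}|)$ times the integral \eqref{euler} for $G_{K,S}$.
\end{proof}

\section{Euler classes via stationary phase}\label{sec:phase}

In this section $G\subset(\C^*)^N$ is any finite group and $q$ is any vector. We show that $\cG$ and $\cT$ have the same terms of full support. We call $|a|$ the degree of $a$, and write $\partial_b=\partial/\partial t_b$.

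\subsection{Frames}
Let $\Sigma$ be a simplicial cone generated by $N$ vectors of $M$ of degree one. We allow some of its facets to be removed. Let $f=\sum t_ay^a$, summed over the points of $M$ of degree one in the closure of $\Sigma$. The coefficients are generic, and $\KK$ is an algebraically closed field containing them. By rescaling $y$ we may assume that the generators have coefficient $1$. We then write $t=0$ for the vanishing of the other coefficients. After a linear change of coordinates, which preserves degrees, $\Sigma$ is the positive orthant and $f$ has the form given in the introduction.

Let $\cO$ be the span of the $y^a$ with $a\in\Sigma\cap M$. Let $\lambda_j$ act on $\cO[z]$ as $z\,y_j\partial/\partial y_j+f_j$. These operators commute. A \emph{frame} is a set of monomials $y^\alpha$, possibly rescaled by constants, that is a basis of $\cO[z]$ over $\KK[\lambda,z]$. For the orthant at $t=0$ we have
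\begin{equation}\label{rule}
y^{a+e_j}=(\lambda_j-a_jz)\,y^a.
\end{equation}
So the lattice points of the half-open fundamental parallelepiped of $\Sigma$ form a frame at $t=0$. They do so for generic $t$ as well, since each graded piece is finite-dimensional. We call this the \emph{standard frame}.

Let $\zeta_i$ be the critical points of $f-\sum\lambda_j\log y_j$ on the torus with character lattice $M$. Let $U=\diag(u_i)$ contain the critical values. Put $f_{jk}=y_k\,\partial f_j/\partial y_k$ and $H=\det(f_{jk})$. At $t=0$ the critical point equations are $y_j=\lambda_j$. Hence the $\zeta_i$ are nondegenerate, and their number is the size of a frame. Given a frame, let $\sY_{i\alpha}$ be the formal stationary phase expansion at $\zeta_i$ of
$$(-2\pi z)^{-N/2}\int y^\alpha\,e^{(f-\sum\lambda_j\log y_j)/z}\,\frac{dy_1\cdots dy_N}{y_1\cdots y_N}.$$
Thus
$$\sY=e^{U/z}\sR,\qquad\sR=(1+zR_1+\cdots)\Psi,\qquad\Psi_{i\alpha}=(y^\alpha H^{-1/2})(\zeta_i),$$
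and $\Psi$ is invertible.

Fix a point $b$ of degree one in the closed cone. Let $\sB(\lambda,z)$ be defined by $y^by^\alpha=\sum_\beta\sB_{\beta\alpha}y^\beta$. Put $g=\diag(y^b(\zeta_i))$, $\mu_\alpha=|\alpha|-N/2$ and $\mu=\diag(\mu_\alpha)$. Integration by parts gives
\begin{equation}\label{shift}
z\,\partial_b\sY=\sY(\lambda-zb,z)=\sY\sB,\qquad\sB|_{z=0}=\Psi^{-1}g\Psi.
\end{equation}
The entry $\sB_{\beta\alpha}$ is homogeneous of degree $1+|\alpha|-|\beta|$. In particular
$$\sB_{\alpha\alpha}=\ell_\alpha(\lambda)+\gamma_\alpha z,$$
where $\ell_\alpha$ is a linear form and $\gamma_\alpha$ is independent of $\lambda$. We will compare
\begin{align*}
Q_b&=\frac12\tr(gR_1)+\frac1{48}\sum_i\partial_b\log H(\zeta_i)+\frac1{24}\sum_\alpha\ell_\alpha(q),\\
T_b&=\sum_\alpha\Big(\frac12\mu_\alpha\gamma_\alpha+\kappa(\mu_\alpha)\,\ell_\alpha(b)\Big).
\end{align*}
Both are rational functions of $(t,\lambda)$. They are unchanged by the coordinate change above, and a rescaling of $y$ multiplies them by the same factor.

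Suppose we change the basis by a homogeneous matrix $P(\lambda,z)$ that is invertible over the polynomials in $(\lambda,z)$. Then $\sR$ becomes $\sR P$, and $\tr(gR_1)$ increases by
\begin{equation}\label{change}
\tr\big(\sB\,(\partial_zP)P^{-1}\big)\big|_{z=0}.
\end{equation}
This is a polynomial in $\lambda$ of degree zero, so it is independent of $\lambda$.

\begin{lemma}\label{rho}
For the closed orthant and the standard frame, $\sum_{|\alpha|=k}\ell_\alpha(b)=\partial_b\log\rho_k$.
\end{lemma}

\begin{proof}
For $\alpha$ in the frame and $m\in\Z_{\ge0}^N$,
$$(\partial_b\Phi)(y^{\alpha+m})=\sum_jm_jb_j\,y^b\,\Phi(y^{\alpha+m-e_j}).$$
At $z=0$, the operator $\lambda_j$ is multiplication by $f_j$. So the diagonal entry of $\Phi^{-1}\partial_b\Phi$ at $\alpha+m$ is $\sum_jm_jb_j\,\partial\ell_\alpha/\partial\lambda_j$. Since $\sum_mm_js^{|m|}=s/(1-s)^{N+1}$, we get
$$\sum_ks^k\,\partial_b\log\det\Phi_k=\frac s{(1-s)^{N+1}}\sum_\alpha s^{|\alpha|}\ell_\alpha(b).$$
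Multiply by $(1-s)^{N+1}/s$.
\end{proof}

\subsection{Givental's formula in the standard frame}
Take the closed orthant and its standard frame, which is indexed by $M\cap[0,1)^N$. Expanding $e^{\sum t_by^b/z}y^\alpha$ by the rule \eqref{rule} gives $\sum_\beta\widehat\Pi_{\beta\alpha}y^\beta$, where
$$\widehat\Pi_{\beta\alpha}=\sum_{n:\ \{\alpha+b(n)\}=\beta}\frac{t^n}{n!\,z^{|n|}}\prod_j\prod_{0\le c<\alpha_j+b(n)_j}(\lambda_j-cz).$$
The exponential intertwines the action of $\lambda$ at $t$ with the action at $t=0$. Hence $z\,\partial_b\widehat\Pi=\widehat\Pi\sB$.

Define $\widehat\delta_k$ and $\widehat\cT$ like $\delta_k$ and $\cT$, using $\widehat\Pi|_{\lambda=0,z=1}$ in place of $\Pi$. A nonzero term of this matrix has $\supp\beta=\supp\alpha\cup\supp b(n)$. So the matrix is block triangular with respect to supports. One diagonal block is $\Pi$. Each of the others involves only variables $t_b$ with $b$ in a fixed coordinate hyperplane. Therefore
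\begin{equation}\label{hat}
\widehat\cT\text{ and }\cT\text{ have the same terms of full support.}
\end{equation}

Let $C_b$ be the matrix of quantum multiplication by $\partial_b\tau'$ at $\tau'(t)$, in the basis $\one_\alpha$. We use two known results about $\cX$.

\smallskip
(a) \emph{The mirror theorem} \cite{CCIT1,CCIT2}. The $I$-function \eqref{IX}, extended by one variable for each element of $G$, lies on Givental's cone after $z\mapsto-z$. Its partial derivatives are the columns of $\widehat\Pi$, so these span the tangent space. That is, there is a matrix $P$, polynomial in $z$ at each order in $t$, such that
$$\widehat\Pi P=\mathsf L=1+O(z^{-1}),\qquad z\,\partial_b\mathsf L=\mathsf L\,C_b.$$

(b) \emph{The genus-one formula} \cite{Giv}, in the orbifold form of \cite[Theorem 5.10]{Zong}. Let $\widetilde u_i$ be the canonical coordinates, and let $\widetilde\Psi_{i\alpha}$ be the pairing of $\one_\alpha$ with the $i$-th normalized idempotent. The equations $z\,\partial_bY=YC_b$ have a solution $e^{\widetilde U/z}\widetilde\sR$, with $\widetilde\sR=(1+z\widetilde R_1+\cdots)\widetilde\Psi$, such that the genus-one potential of $\cX$ has differential
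$$\sum_i\Big(\frac12(\widetilde R_1)_{ii}\,d\widetilde u_i-\frac1{24}\,d\log\widetilde\Psi_{i0}\Big).$$
This solution is normalized by quantum Riemann--Roch \cite{Ts,FLZ}: at $t=0$,
\begin{equation}\label{stirling}
\widetilde\sR_{i\alpha}=\widetilde\Psi_{i\alpha}\exp\Big(-\sum_j\sum_{m\ge1}\frac{B_{m+1}(\alpha_j)}{m(m+1)}\Big(\frac z{\lambda_j}\Big)^m\Big),
\end{equation}
where $B_m$ is the Bernoulli polynomial.

\begin{proposition}\label{givental}
For each $b\in A$, we have $\partial_b(\cG-\widehat\cT)=Q_b-T_b$ in the standard frame.
\end{proposition}

\begin{proof}
The factorization in (a) can be solved order by order in $t$. This shows that $P|_{t=0}=1$, and that $P_{\beta\alpha}$ is a homogeneous polynomial in $(\lambda,z)$ of degree $|\alpha|-|\beta|$. Comparing the differential equations of $\widehat\Pi$ and $\mathsf L$ gives
\begin{equation}\label{gauge}
\sB P+z\,\partial_bP=PC_b.
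\end{equation}
At $\lambda=0$, the matrix $P$ is block triangular with respect to degree, and $\mathsf L$ is block unipotent in the opposite direction. Take the minors of $\widehat\Pi P=\mathsf L$ on the indices of degree at most $k$. We find that the diagonal block of $P$ in degree $k$ has determinant $1/\widehat\delta_k$. As $\widehat\delta_0=1$, the matrix $P$ fixes the basis vector of index $0$.

By \eqref{shift} and \eqref{gauge}, $\sY P$ solves the same equations as $e^{\widetilde U/z}\widetilde\sR$. At $t=0$ our integral is a product of Gamma integrals, and $\Psi=|G|\widetilde\Psi$. Stirling's formula for $\Gamma(\alpha_j-\lambda_j/z)$ and \eqref{stirling} show that $\sR=|G|\widetilde\sR$ there. Subtract from $U$ and $\widetilde U$ their values at $t=0$. Uniqueness of solutions then gives $e^{U/z}\sR P=|G|e^{\widetilde U/z}\widetilde\sR$. Since $\sR P$ and $\widetilde\sR$ are invertible power series in $z$, we conclude that $\partial_b\widetilde U=\partial_bU=g$ and $\sR P=|G|\widetilde\sR$. In particular $|G|\widetilde\Psi_{i0}=H(\zeta_i)^{-1/2}$.

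The class $c_1(\EE)$ is $1/24$ times the push-forward of $1$ under the nonseparating gluing map. By Proposition \ref{wall} and the gluing axiom,
$$\partial_b\langle\!\langle c_1(\EE)\,\Omega^\lambda\rangle\!\rangle=\frac1{24}\tr C_b=\frac1{24}\sum_\alpha\ell_\alpha(\lambda).$$
Combining this with (b) and \eqref{change}, we obtain
$$\partial_b\cG=Q_b+\tfrac12\tr(\sB_0X).$$
Here $\sB|_{\lambda=0}=\sB_0+z\sB_1+\cdots$, $P|_{\lambda=0}=P_0+zP_1+\cdots$ and $X=P_1P_0^{-1}$.

The first two orders of \eqref{gauge} give $[\sB_0,X]+\sB_1+(\partial_bP_0)P_0^{-1}=0$. Multiply by $\mu$ and take the trace. Since $[\mu,\sB_0]=\sB_0$, this yields
$$\tr(\sB_0X)=-\sum_\alpha\mu_\alpha\gamma_\alpha+\partial_b\sum_k\mu_k\log\widehat\delta_k.$$
Lemma \ref{rho} completes the proof.
\end{proof}

\subsection{Interior directions}

\begin{proposition}\label{interior}
If $\Sigma$ is closed and $b$ lies in its interior, then $Q_b=T_b$ in every frame.
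\end{proposition}

\begin{proof}
We may assume that $\Sigma$ is the orthant. All terms of $t_b\partial_b\cG$ have full support, so they are independent of $\lambda$ by \eqref{euler}. By Proposition \ref{givental}, $Q_b$ is independent of $\lambda$ in the standard frame. By \eqref{change}, this holds in every frame. We evaluate the three terms of $Q_b$ at $\lambda=b$, where the critical points are still nondegenerate.

\smallskip
\emph{The first term.} The substitution $y^a\mapsto s^{|a|}y^a$ gives
$$\sR(s\lambda,sz)=\sR(\lambda,z)\,s^\mu,\qquad u_i(s\lambda)=s\,u_i(\lambda)-|\lambda|\,s\log s.$$
At a critical point $f=\sum f_j=|\lambda|$, so $e^{-U(b)}=e^{-1}g$. For $\lambda=b$, the shift in \eqref{shift} is the rescaling by $s=1-z$. Therefore
$$\sR(b,z)\,\sB=e^{-1}(1-z)^{1-1/z}\,g\;\sR\Big(b,\frac z{1-z}\Big)(1-z)^\mu.$$
Taking traces gives
$$\sum_\alpha\big(\ell_\alpha(b)+\gamma_\alpha z\big)\,e\,(1-z)^{1/z-1-\mu_\alpha}=\tr\Big(g\,\sR\big(b,\tfrac z{1-z}\big)\sR(b,z)^{-1}\Big)=\tr g+z^2\tr(gR_1)+O(z^3).$$
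On the left,
$$e\,(1-z)^{1/z-1-\mu}=1+\Big(\mu+\frac12\Big)z+\Big(\frac{\mu^2}2+\mu+\frac7{24}\Big)z^2+O(z^3).$$
The coefficient of $z$ yields
\begin{equation}\label{first}
\sum_\alpha\gamma_\alpha=-\sum_\alpha\Big(\mu_\alpha+\frac12\Big)\ell_\alpha(b).
\end{equation}
Using this in the coefficient of $z^2$, we get
\begin{equation}\label{second}
\tr(gR_1)=\sum_\alpha\Big(\mu_\alpha\gamma_\alpha+\Big(\frac{\mu_\alpha(\mu_\alpha+1)}2+\frac1{24}\Big)\ell_\alpha(b)\Big).
\end{equation}

\emph{The second term.} Let $(f^{jk})$ be the inverse of $(f_{jk})$. Since $\sum_kf_{jk}=f_j$, at each critical point
\begin{equation}\label{inverse}
\sum_kf^{jk}\lambda_k=1\qquad\text{for all }j.
\end{equation}
Differentiating $f_j=\lambda_j$ at $\lambda=b$ gives $\partial_b\log y_j(\zeta_i)=-y^b(\zeta_i)$ for all $j$. As $H$ is homogeneous of degree $N$,
$$\partial_b\log H(\zeta_i)=y^b\sum_{j,k}f^{jk}b_jb_k-Ny^b=(1-N)\,y^b(\zeta_i).$$
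So the second term of $Q_b$ is $\frac{1-N}{48}\sum\ell_\alpha(b)$.

\smallskip
\emph{The third term.} For general $\lambda$, put $h^{jk}=\sum_i(y^bf^{jk})(\zeta_i)$. Then $h^{jk}\,d\lambda_1\cdots d\lambda_N$ is the trace of the form
$$y^b\,Hf^{jk}\,\frac{dy_1\cdots dy_N}{y_1\cdots y_N}$$
under the finite map $(f_1,\dots,f_N):\operatorname{Spec}\cO\to\mathbb A^N$. The cofactor $Hf^{jk}$ lies in $\cO$ and $b$ is interior, so this form is regular in codimension one. Hence $h^{jk}$ is a polynomial in $\lambda$. It has degree zero, so it is constant. By \eqref{inverse}, $\tr g=\sum_kh^{jk}\lambda_k$ for every $j$. Thus $h^{jk}$ is independent of $j$, and by symmetry also of $k$. It follows that $\tr g=\sum\ell_\alpha(\lambda)$ is a multiple of $|\lambda|$. So the third term of $Q_b$ is $\frac{|q|}{24}\sum\ell_\alpha(b)$.

The proposition now follows from \eqref{second} and $\frac1{48}+\frac{1-N}{48}+\frac{|q|}{24}=\frac{2-\hat c}{48}$.
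\end{proof}

\subsection{Boundary directions}
If $b$ has a zero entry, we enlarge the cone so that $b$ becomes interior, and then degenerate.

\begin{proposition}\label{boundary}
For the closed orthant, the standard frame and any $b\in A$, the series $t_b(Q_b-T_b)$ has no term of full support.
\end{proposition}

\begin{proof}
We may assume $b_1>0$. Put $v=Ne_1-e_2-\dots-e_N$, which has degree one. Let $\Sigma$ be the closed cone on $v,e_2,\dots,e_N$. Then $e_1$, and hence $b$, is interior to $\Sigma$. Subdivide $\Sigma$ into the orthant $\Sigma_1$ and the cones $\Sigma_k$, $2\le k\le N$, generated by $v$ and the $e_j$ with $j\ne k$. These are the domains of linearity of
$$h=\max(h_1,\dots,h_N),\qquad h_1=0,\quad h_k(a)=-a_k\quad(k\ge2).$$
The generators of each $\Sigma_k$ span $\Z^N$, and those of $\Sigma$ span a sublattice of index $N$. Let $\Sigma_k^\circ=\Sigma_k\setminus\bigcup_{l<k}\Sigma_l$. This is $\Sigma_k$ with $k-1$ facets removed.

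Put $\widetilde y^a=\epsilon^{h(a)}y^a$ and $f^\epsilon=\sum t_a\widetilde y^a$. The sum is over the lattice points of degree one in $\Sigma$, with $t_v=t_{e_j}=1$. Up to rescaling $y$, this is a generic polynomial for $\Sigma$. We expand in the remaining $t_a$ and in a root of $\epsilon$. Let $f^{(k)}=\sum_{a\in\Sigma_k}t_ay^a$, so that $f^{(1)}$ is the original $f$.

At $\epsilon=0$, the product $\widetilde y^a\widetilde y^{a'}$ is $\widetilde y^{a+a'}$ if $a$ and $a'$ lie in a common $\Sigma_k$, and is zero otherwise. The monomials outside $\bigcup_{l<k}\Sigma_l$ therefore span a submodule. The successive quotients are the modules $\cO[z]$ of the pairs $(\Sigma_k^\circ,f^{(k)})$. Hence the $\widetilde y^\alpha$, with $\alpha$ running over the $N$ standard frames of these pairs, form a frame for $(\Sigma,f^\epsilon)$. In this frame $\sB|_{\epsilon=0}$ is block triangular. Its $k$-th diagonal block is the matrix $\sB$ of $(\Sigma_k^\circ,f^{(k)})$ if $b\in\Sigma_k$, and is zero otherwise.

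The rescaling $y^a\mapsto\epsilon^{-h_k(a)}y^a$ turns $\widetilde y^a$ into $\epsilon^{h(a)-h_k(a)}y^a$. As $\epsilon\to0$, this tends to $y^a$ if $a\in\Sigma_k$ and to zero otherwise. So the $|G|$ critical points for $f^{(k)}$ deform to critical points for $f^\epsilon$. For different $k$ they have different orders in $\epsilon$, so we obtain all $N|G|$ critical points. It also follows that $\sR$ is regular at $\epsilon=0$ and is block triangular there. Its diagonal blocks are the matrices $\sR$ of the pairs $(\Sigma_k^\circ,f^{(k)})$. The same then holds for $R_1$.

Apply Proposition \ref{interior} to $(\Sigma,f^\epsilon)$ in this frame, and set $\epsilon=0$. We obtain
$$\sum_{k:\ b\in\Sigma_k}(Q_b-T_b)\big(\Sigma_k^\circ,f^{(k)}\big)=0.$$
Now set $t_a=0$ for the variables with $a\notin\Sigma_1$. A summand with $k\ge2$ occurs only if $b_k=0$, and it involves only the $t_a$ with $a_k=0$. After multiplication by $t_b$ it has no term of full support. The summand $k=1$ is the series in the statement.
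\end{proof}

\subsection{A proof of Theorem \ref{main}}
By Propositions \ref{givental} and \ref{boundary}, $t_b\partial_b(\cG-\widehat\cT)$ has no term of full support for any $b\in A$. Together with \eqref{hat}, this shows that $\cG$ and $\cT$ have the same terms of full support. Applying this to the group $G_{K,S}$ gives $[\cG_{K,S}]_S=[\cT_{K,S}]_S$. Theorem \ref{main} now follows from Propositions \ref{wall} and \ref{faces}. \qed

\section{Explicit computations}\label{sec:explicit}

\subsection{Calabi--Yau polynomials}

\begin{proof}[Proof of Corollary \ref{CY}]
Since $q$ has full support, $\cF_1=\frac\chi{24}\log I_0+\cT$. The ages are integers between $0$ and $N-1$.

Modulo the $f_j$ we have $y^{a+e_j}\equiv-tq_j\,y^{a+q}$. Apply this rule repeatedly to a monomial of degree $k\le N-1$. Each step preserves the degree and adds $q$ to the class of the exponent modulo $\Z^N$. Since $|\{-q\}|=N-1$, the exponent reaches $[0,1)^N$ at the latest when its class is that of $-q$. By induction on $k$, the map $\Phi_k$ is surjective for every $t\in\C$. So the polynomial $\det\Phi_k$ equals $1$ for $k\le N-1$, and $\rho_k=1$ for $k\le N-2$.

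At $\lambda=q$ the critical points satisfy $y_j=q_j(1-ty^q)$. Thus $y^q=w/(1+tw)$, where $w$ runs over the solutions of $w^d=\prod q_j^{dq_j}$. Lemma \ref{rho} gives $\partial_t\log\rho_{N-1}=\tr g$, so
$$\rho:=\rho_{N-1}=\prod_w(1+tw)=1-(-t)^d\prod_jq_j^{dq_j}.$$
At $\lambda=0$ we have $\det\widehat\Pi=D_{N-1}$ and $\partial_t\log\det\widehat\Pi=\sum\gamma_\alpha$. Hence $D_{N-1}=\rho^{-(N-1)/2}$ by \eqref{first}. Summation by parts in \eqref{T} gives
$$\cT=-\frac12\sum_{k=1}^{N-2}\log D_k+\Big(-\frac{(N-1)(N-2)}8+\frac{N(N-2)}{16}+\frac{4-N}{48}\Big)\log\rho.$$
The coefficient of $\log\rho$ equals $-(N-1)(3N-8)/48$.
\end{proof}

\subsection{The Fermat polynomial of degree $N$}

\begin{proof}[Proof of Corollary \ref{Fermat}]
The narrow indices are $(k+1)q$ for $0\le k\le N-2$, and only $2q$ is marginal. By \eqref{Pi}, $\Pi_{(k+1)q,(l+1)q}=\partial_t^lI_k$. This proves the first assertions.

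Put $s=(-t/N)^N$, so that $\rho=1-s$ and
$$I_k=\frac{t^k}{k!}+\frac{(k+1)^N}{(N+k)!}\,t^ks+O(t^ks^2).$$
The triangular matrix $\big(t^{k-l}/(k-l)!\big)$ has inverse $\big((-t)^{k-l}/(k-l)!\big)$. Therefore the coefficient of $s$ in $\log D_p$ is
$$\frac1{N!}\sum_{0\le k\le l<p}(-1)^{l-k}\binom N{l-k}(k+1)^N.$$
Summing over $l$, and then over $1\le p\le N-2$, gives
$$\frac1{N!}\sum_j(-1)^{N-j}\binom{N-2}jj^N=\frac{(N-2)(3N-5)}{24}.$$
Here the alternating sum counts surjections from $N$ points to $N-2$ points. So the coefficient of $s$ in $\cF_1$ is
$$\frac\chi{24\,N!}+\frac{(N-1)(3N-8)-(N-2)(3N-5)}{48}=\frac{\chi-N!}{24\,N!}.$$
As $I_1/I_0=t+O(t^{N+1})$, the formula for $\Theta_{1,N}$ follows.
\end{proof}

The first values are as follows.
\begin{center}
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{|c|ccccc|}
\hline
$N$&$3$&$4$&$5$&$6$&$7$\\
\hline
$\chi$&$0$&$24$&$-200$&$2610$&$-39984$\\
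$\Theta_{1,N}$&$\frac1{108}$&$0$&$\frac8{1875}$&$\frac{35}{20736}$&$\frac{268}{117649}$\\
\hline
\end{tabular}
\end{center}
The entry for $N=3$ is the main theorem of \cite{LLSZ}. The entry for $N=5$ agrees with the formula of \cite{GR}, after the change of sign convention. For the cubic the whole potential is
$$\cF_1=-\frac12\log I_0-\frac1{24}\log\Big(1+\frac{t^3}{27}\Big).$$
This gives $\Theta_{1,6}=1/243$, as required by the Chazy equation of \cite{LSZ}.

\subsection{The other elliptic Fermat pairs}
We end with two examples in which a term with $K\ne\emptyset$ contributes. Let $G=\langle J\rangle$, and let $W=x_1^4+x_2^4+x_3^2$ or $W=x_1^6+x_2^3+x_3^2$. Keep only $t=t_b$, with $b=(\frac12,\frac12,0)$ or $b=(\frac23,\frac13,0)$ respectively. Then $\chi=0$ and $S=\{1,2\}$, with $c_{\emptyset,S}=1$ and $c_{\{3\},S}=-1$.

The group $G_{\{3\},S}$ consists of the elements of $G_{\emptyset,S}$ of integer age. So only the ages $\frac12$ and $\frac32$ survive in the difference. As in the proof of Corollary \ref{CY}, Lemma \ref{rho} and \eqref{first} give
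$$\rho_{1/2}=1,\qquad\rho_{3/2}=\rho,\qquad\delta_{1/2}=I_0,\qquad\delta_{3/2}=\frac1{\rho I_0},$$
with $\rho=1-t^2/4$ or $\rho=1+4t^3/27$. In both cases $\cF_1=-\frac12\log I_0-\frac1{24}\log\rho$. Since $I_0=1+t^2/32+\cdots$ or $I_0=1-7t^3/648+\cdots$, we find
$$\langle\one_{J^3},\one_{J^3}\rangle_{1,2}^{(x_1^4+x_2^4+x_3^2,\,\mu_4)}=-\frac1{96},\qquad\langle\one_{J^5},\one_{J^5},\one_{J^5}\rangle_{1,3}^{(x_1^6+x_2^3+x_3^2,\,\mu_6)}=-\frac1{216}.$$
These are the initial values that the reconstruction of \cite{LSZ} requires for these two pairs.

\end{document}
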